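\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Wa}{{W^{\alpha,2}}}
\newcommand{\jp}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{A globally convergent algorithm to recover rough potentials\\ from fixed angle scattering data}
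\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an iteration that recovers a compactly supported potential $q\in W^{\alpha,2}(\R^d)$, of any size, from the scattering amplitudes of two opposite plane waves. It converges geometrically in every dimension $d\ge2$, provided that $\alpha\ge0$ and $\alpha>d/2-11/6$. In dimensions two and three this covers all square integrable potentials. In the same range the map from the potential to the data is bi-Lipschitz on bounded sets. The exponent $d/2-11/6$ is sharp, since below it the Born approximation need not belong to $W^{\alpha,2}$.
\end{abstract}

\section{Introduction and statement of results}

Let $q$ be a real or complex potential in $\R^d$, $d\ge2$, which vanishes outside the ball $B(0,R)$. A plane wave with wave number $k>0$ and direction $\theta_0\in S^{d-1}$ produces the field $u=e^{ik\theta_0\cdot x}+u_s(x,\theta_0,k)$, where $(\Delta+k^2)u=qu$ and $u_s$ is outgoing. Equivalently, $u_s$ solves the Lippmann--Schwinger equation
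\begin{equation}\label{LS}
u_s=R_k(qu),\qquad R_k=(\Delta+k^2+i0)^{-1}.
\end{equation}
Far from the potential one measures the scattering amplitude
\[
u_\infty(\theta,\theta_0,k)=\int_{\R^d}e^{-ik\theta\cdot y}q(y)u(y,\theta_0,k)\,dy,\qquad \theta\in S^{d-1}.
\]
As in \cite{BCLV}, the \emph{fixed angle data} are the two functions $u_\infty(\cdot,\pm\theta_0,\cdot)$. They can be collected in the Born approximation $q_{\theta_0}$, which is defined by
\[
\widehat{q_{\theta_0}}\big(k(\theta\mp\theta_0)\big)=u_\infty(\theta,\pm\theta_0,k).
\]
We want to compute $q$ from these data. Only large $k$, for which \eqref{LS} is uniquely solvable, will be used.

An early reconstruction, due to Prosser \cite{Pr}, is a formal inversion of the Born series. Stefanov \cite{St} proved uniqueness for small and for generic potentials in $W^{4,\infty}(\R^3)$. Ruiz \cite{Ru} showed that $q_{\theta_0}$ contains the main singularities of $q$. Mero\~no \cite{Me} proved that $q_{\theta_0}-q$ is smoother than $q\in\Wa$ if $\alpha\ge0$ and $\alpha>d/2-3/2$; his counterexamples leave room for a gain whenever $\alpha>d/2-2$.

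Barcel\'o, Castro, Luque and Vilela \cite{BCLV}, building on the numerical scheme in \cite{BCR}, gave an iteration that converges to $q$ in $\Wa$. They assume that $q$ is real, that $\|q\|_\Wa$ is small, and that
\begin{equation}\label{oldrange}
0<\alpha\le1,\qquad \frac d2-\frac d{d-1}<\alpha<\frac d2,
\end{equation}
which forces $d\le4$. The resulting uniqueness theorem appears in \cite{B6}.

For large potentials, Rakesh and Salo \cite{RS1,RS2} proved uniqueness in $C_c^\infty$ by adapting the Carleman method of Bukhgeim and Klibanov. Under an a priori bound in $C^{d+4}$ they also obtained Lipschitz stability in $L^2$, in terms of time domain measurements on a sphere around the support. They do not give a reconstruction. Without smoothness, Hu, Zhang, Zheng and Zou \cite{HZZZ} determine the support of a bounded potential in $\R^3$, when it is convex and $q$ has a sign near its boundary. The preprint \cite{Si} announces uniqueness for smooth potentials from only one of the two directions. We neither use that claim nor address that question.

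In this paper we remove the smallness assumption from the theorem of \cite{BCLV}, and we replace \eqref{oldrange} by the larger range
\begin{equation}\label{range}
d\ge2,\qquad \alpha\ge0,\qquad \alpha>\frac d2-\frac{11}6 .
\end{equation}
We fix an arbitrary $M>0$ and work in the class
\[
\cM=\{q\in\Wa(\R^d):\ \operatorname{supp}q\subset\overline{B(0,R)},\ \|q\|_\Wa\le M\}.
\]

To describe the algorithm we first pass to complex wave numbers. Choose coordinates with $\theta_0=e_d$. For a large $k_0=k_0(d,\alpha,R,M)$ put
\[
\Omega_+=\{k\in\C:|k|\ge k_0,\ 0\le\arg k<\pi\},\qquad\Omega_-=-\Omega_+ .
\]
We will see that \eqref{LS} can be solved for all $k\in\Omega_+$. The two directions then combine into one family,
\[
\psi_k(x)=e^{-ikx_d}u_s(x,\pm\theta_0,\pm k),\qquad k\in\Omega_\pm,\quad |x|<R+1,
\]
which satisfies $\Delta_k\psi_k=q+q\psi_k$ with $\Delta_k=\Delta+2ik\partial_d$. Take $\chi\in C_c^\infty(B(0,R+1))$ equal to $1$ near $\overline{B(0,R)}$, and put $f_k=\chi\psi_k$. Then
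\begin{equation}\label{eqf}
\Delta_kf_k=q+qf_k+F_k,\qquad F_k=2\nabla\chi\cdot\nabla\psi_k+(\Delta_k\chi)\psi_k .
\end{equation}
The family $F=(F_k)$ is obtained from the data by a linear procedure. For real $k$, expanding $u_\infty$ in spherical harmonics gives $u_s$ in $|x|>R$ (see \cite{CK}), and hence $F_k$. Moreover $F_k$ is continuous in $\Omega_\pm$ and holomorphic in the interior, so it is determined by its values for real $k$, for instance through Carleman's formula \cite{Ai}.

For $\xi=\eta+i\nu\in\C^d$ let $\hat g(\xi)=\int e^{-ix\cdot\xi}g(x)\,dx$. The symbol of $-\Delta_k$ is
\[
\sigma_k(\xi)=\xi\cdot\xi+2k\xi_d=2\xi_d\,(k-\kappa(\xi)),\qquad \kappa(\xi)=-\frac{\xi\cdot\xi}{2\xi_d}.
\]
For real $\xi$ with $|\xi|\ge2k_0$ we have $|\kappa(\xi)|\ge k_0$ and
\begin{equation}\label{born}
\widehat{q_{\theta_0}}(\xi)=\hat q(\xi)+\widehat{q\psi_{\kappa(\xi)}}(\xi).
\end{equation}
For complex $\xi$, the transform of \eqref{eqf} at $k=\kappa(\xi)$ likewise gives $\hat q(\xi)$, up to a nonlinear term that is small when $\kappa(\xi)$ is large. The idea is to use a norm in which the remaining values of $\xi$ are negligible.

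Take parameters $A\ge1$ and $\tau\ge2k_0$, and put $\mu=A\tau$. Define
\begin{gather*}
\Gamma=\{k\in\C:|\Im k|=\tau\},\qquad
d\gamma(\xi)=(2\pi)^{-d}(\pi\mu^2)^{-d/2}e^{-|\nu|^2/\mu^2}d\eta\,d\nu,\\
\cG=\big\{\xi\in\C^d:\ |\xi_d|\ge\tau,\ \ |\xi_d|\,|\Im\kappa(\xi)|\ge2\tau(|\xi|+|\kappa(\xi)|)\big\}.
\end{gather*}
Note that $|\Im\kappa|\ge2\tau$ on $\cG$. The Poisson kernel of $\{|\Im z|>\tau\}$ is $\cP(z,k)=\frac{|\Im z|-\tau}{\pi|z-k|^2}$ if $z$ and $k\in\Gamma$ lie on the same side of the real axis, and $\cP(z,k)=0$ otherwise. For a function $p$ and families $g=(g_k)_{k\in\Gamma}$, $h=(h_k)_{k\in\Gamma}$ we set
\begin{align*}
\cB(p,h)(\xi)&=-1_{\cG}(\xi)\int_\Gamma\cP(\kappa(\xi),k)\,\hat h_k(\xi)\,|dk|+1_{\cG^c}(\xi)\,\hat p(\xi),\\
\cR(p,g,h)_k(\xi)&=-1_{\cG}(\xi)\,\frac{\hat p(\xi)+\hat h_k(\xi)}{\sigma_k(\xi)}+1_{\cG^c}(\xi)\,\hat g_k(\xi).
\end{align*}
Two maps take a function $G$ on $\C^d$ back to $\R^d$. The first is
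\[
\cS G(x)=e^{-\mu^2|x|^2}\int_{\C^d}e^{ix\cdot\bar\xi}\,G(\xi)\,d\gamma(\xi).
\]
The second is the least squares fit $\Pi G$, that is, the $p\in\cM$ which minimizes $\|\hat p-G\|_*$, where
\[
\|G\|_*^2=\int_{\C^d}\frac{|G(\xi)|^2}{|\xi_d|+\mu}\,d\gamma(\xi).
\]
Starting from $q_0=0$ and $f^0=0$, the iteration is
\begin{equation}\label{iteration}
r^n=F+q_nf^n,\qquad q_{n+1}=\Pi\,\cB(q_n,r^n),\qquad f^{n+1}=\cS\,\cR(q_n,f^n,r^n).
\end{equation}
It does not require solving any direct problem. Finally we take the highest real frequencies from the Born approximation:
\[
\widehat{q_n^*}=1_{\{|\xi|\le T_n\}}\,\widehat{q_n}+1_{\{|\xi|>T_n\}}\,\widehat{q_{\theta_0}},\qquad T_n=2^{n/(2\alpha+1)}\tau .
\]

\begin{theorem}\label{main}
Assume \eqref{range} and let $R,M>0$. There are positive constants $A$ and $c$, depending on $d$ and $\alpha$, and $\tau_0=\tau_0(d,\alpha,R,M)$, such that the following holds for $\tau\ge\tau_0$. For every $q\in\cM$ the sequence \eqref{iteration} is well defined, and
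\[
\|q_n-q\|_{W^{-1/2,2}}\le C2^{-n},\qquad \|q_n^*-q\|_\Wa\le C2^{-cn},
\]
where $C=C(d,\alpha,R,M,\tau)$.
\end{theorem}

In particular, the fixed angle data determine every compactly supported potential in $\Wa$, for $\alpha$ as in \eqref{range}. The determination is stable in terms of the far field itself.

\begin{theorem}\label{stability}
Assume \eqref{range}, and let $R,M>0$ and $T\ge2k_0$. There is $C=C(d,\alpha,R,M,T)$ such that for all $q,\tilde q\in\cM$,
\begin{equation}\label{bilip}
C^{-1}\|q-\tilde q\|_\Wa\le\big\|\jp\xi^\alpha\big(\widehat{q_{\theta_0}}-\widehat{\tilde q_{\theta_0}}\big)\big\|_{L^2(|\xi|>T)}\le C\|q-\tilde q\|_\Wa .
\end{equation}
Moreover, for some $\alpha'=\alpha'(d,\alpha)>\alpha$,
\begin{equation}\label{gain}
\big\|\jp\xi^{\alpha'}\big(\widehat{q_{\theta_0}}-\hat q\big)\big\|_{L^2(|\xi|>T)}\le C .
\end{equation}
\end{theorem}

\begin{theorem}\label{sharp}
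Let $d\ge4$ and $d/2-2<\alpha\le d/2-11/6$. There are real potentials $q\in\Wa$, supported in $B(0,R)$ and of arbitrarily small norm, for which the left side of \eqref{gain} is infinite for all large $T$ and all
\[
\alpha'>\alpha_0:=\alpha-\frac34\Big(\frac d2-\frac{11}6-\alpha\Big).
\]
\end{theorem}

\begin{remark}
For $d=2,3$, condition \eqref{range} allows every $\alpha\ge0$. For $d=4$ it reads $\alpha>1/6$, while \eqref{oldrange} reads $2/3<\alpha\le1$. By Theorem \ref{sharp}, estimate \eqref{gain} fails at $\alpha=d/2-11/6$. For $d/2-2<\alpha<d/2-11/6$, neither $q_{\theta_0}$ nor $q_n^*$ need lie in $\Wa$, so Theorem \ref{main} and \eqref{bilip} fail as stated, even for small potentials. We do not know whether uniqueness alone persists for $d/2-2<\alpha\le d/2-11/6$.
\end{remark}

\begin{remark}
The proof gives $\tau_0$ polynomial in $M$, but the lower bound in \eqref{bilip} comes from compactness and is not explicit. Theorem \ref{main} concerns exact data. The computation of $F$ is an analytic continuation and is ill conditioned, and we make no claim about numerical performance.
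\end{remark}

\begin{remark}
Several ideas come from earlier work. Joining the two directions in one family is a stationary counterpart of the gluing of two waves in \cite{RS1}. The measure $\gamma$ is that of the Bargmann transform \cite{Ba}, and it plays the role of a Carleman weight. Baudouin, de Buhan and Ervedoza \cite{BBE} obtained global convergence from a Carleman weight and a projection on a bounded set, for a wave equation with nonvanishing initial data. Norms weighted by the symbol, like those below, are used by H\"ormander \cite{Ho} and by Haberman and Tataru \cite{HT}.
\end{remark}

\paragraph{Notation.}
The product $\xi\cdot\zeta$ is bilinear, $\xi=(\xi',\xi_d)$, $\jp\eta=(1+|\eta|^2)^{1/2}$ and $\|q\|_\Wa=\|\jp\eta^\alpha\hat q\|_{L^2}$. For $N=1,2,4,\dots$, the operator $P_N$ restricts the Fourier transform to $N\le\jp\eta<2N$. We put
\[
d_*=\max(d,3),\qquad\delta=\tfrac13\min\big(1,\ \alpha-\tfrac{d_*}2+\tfrac{11}6\big),
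\]
so that $\delta>0$ under \eqref{range}. From now on $C$ and $c$ depend at most on $d,\alpha,R$, while $C_M$ may also depend on $M$ and $\tau$.

Section 2 contains the proofs of Theorems \ref{main} and \ref{stability}. Section 3 contains the example that proves Theorem \ref{sharp}.

\section{Proofs}

Both theorems rest on two key points. Proposition \ref{nonlinear} controls the nonlinear terms, and Proposition \ref{linear} shows that $\cG^c$ is negligible. We state and use them in the first subsection, and prove them in the second.

\subsection{Proofs of Theorems \ref{main} and \ref{stability}}

For $\mu\ge1$ consider the weights
\[
w_{k,\mu}(\xi)=|\sigma_k(\xi)|+\mu(|k|+|\xi|+\mu),\qquad w_k=w_{k,1}\le w_{k,\mu}.
\]
Expanding $\sigma_k$ around $\zeta$ gives
\begin{equation}\label{temperate}
w_{k,\mu}(\xi)\le(1+|\xi-\zeta|/\mu)^2\,w_{k,\mu}(\zeta),\qquad\xi,\zeta\in\C^d .
\end{equation}
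For fixed $k$ and $\nu$, and with $\xi=\eta+i\nu$, let
\[
\|g\|_{X_{k,\nu}}^2=\int_{\R^d}w_k(\xi)|\hat g(\xi)|^2d\eta,\qquad
\|h\|_{Y_{k,\nu}}^2=\int_{\R^d}\frac{|\hat h(\xi)|^2}{w_k(\xi)}\,d\eta .
\]
We omit $\nu$ when it is zero. As sets, $X_k=W^{1,2}$ and $Y_k=W^{-1,2}$. The errors in the iteration are measured by $\|p\|_\cH=\|\hat p\|_*$ and by
\[
\|g\|_\cX^2=\int_\Gamma|k|^{-\delta}\int_{\C^d}w_{k,\mu}|\hat g_k|^2\,d\gamma\,|dk|,\qquad
\|h\|_\cY^2=\int_\Gamma\int_{\C^d}\frac{|\hat h_k|^2}{w_{k,\mu}}\,d\gamma\,|dk| .
\]

Let $\Phi_k$ be the convolution kernel of $R_k$, and let $\phi\in C_c^\infty$ be radial and equal to $1$ on $B(0,2R+1)$. We denote by $K_k$ the convolution with $\phi\,e^{-ikx_d}\Phi_{\pm k}$, where the sign is such that $0\le\arg(\pm k)<\pi$. For $|x|<R+1$, equation \eqref{LS} becomes
\begin{equation}\label{LSK}
\psi_k=K_k(q+q\psi_k),
\end{equation}
and we use this formula to extend $\psi_k$ to $\R^d$. Given also $\tilde q\in\cM$ and $p\in\Wa$ supported in $\overline{B(0,R)}$, we consider the linear system
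\begin{equation}\label{lin}
v_k=K_k(p+h_k),\qquad h_k=p\psi_k+\tilde qv_k .
\end{equation}
If $p=q-\tilde q$ and $\tilde\psi$ is the field of $\tilde q$, it is solved by $v=\psi-\tilde\psi$ and $h=q\psi-\tilde q\tilde\psi$.

\begin{proposition}\label{nonlinear}
Assume \eqref{range}, let $k_0=C(1+M)^{1/\delta}$ with $C$ large, and let $q,\tilde q,p$ be as above.
\begin{enumerate}
\item[(a)] For $|k|\ge k_0$, equations \eqref{LSK} and \eqref{lin} have unique solutions $\psi_k,v_k\in W^{1,2}$. They are continuous in $k\in\Omega_\pm$ and holomorphic in the interior, and
\[
\|\psi_k\|_{X_k}\le CM|k|^{-1/2},\qquad\|v_k\|_{X_k}\le C\|p\|_\Wa|k|^{-1/2}.
\]
\item[(b)] $\|\jp\xi^{\alpha+\delta/4}\,\hat h_{\kappa(\xi)}(\xi)\|_{L^2(|\xi|>2k_0)}\le CM\|p\|_\Wa$.
\item[(c)] For all $\tau\ge2k_0$ and $\mu\ge1$, and every family $g$,
\[
\|p\psi\|_\cY\le CM\tau^{-\delta/2}\|p\|_\cH,\qquad\|\tilde qg\|_\cY\le CM\tau^{-\delta/2}\|g\|_\cX .
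\]
\end{enumerate}
\end{proposition}

\begin{proposition}\label{linear}
Let $A,\tau\ge1$ and $\mu=A\tau$.
\begin{enumerate}
\item[(a)] $w_{k,\mu}(\xi)\le3A^2|\sigma_k(\xi)|$ for $\xi\in\cG$ and $k\in\Gamma$.
\item[(b)] The map $g\mapsto\hat g$ is an isometry from $L^2(e^{\mu^2|x|^2}dx)$ into $L^2(\gamma)$ with adjoint $\cS$, so that $\cS\hat g=g$. If $\omega=w_{k,\mu}$ or $\omega=(|\xi_d|+\mu)^{-1}$, then for $G\in L^2(\gamma)$,
\[
\|\widehat{\cS G}\|_{L^2(\omega\gamma)}+A^{1/2}\|1_{\cG^c}\widehat{\cS G}\|_{L^2(\omega\gamma)}\le C(d)\|G\|_{L^2(\omega\gamma)} .
\]
\end{enumerate}
\end{proposition}

We also need to know that exact solutions are fixed by $\cB$ and $\cR$.

\begin{lemma}\label{exact}
Let $v_k\in W^{1,2}$ be holomorphic in the interior of $\Omega_\pm$, with $\|v_k\|_{X_k}\le C_M|k|^{-1/2}$. Suppose that $g_k=\chi v_k$ satisfies $\Delta_kg_k=p+h_k$, where $p\in L^2$ has compact support. Then $\|g\|_\cX\le C_M$, $\cB(p,h)=\hat p$ and $\cR(p,g,h)=\hat g$.
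\end{lemma}

\begin{proof}
We have $\hat g_k(\cdot+i\nu)=(2\pi)^{-d}\hat\chi(\cdot+i\nu)*\hat v_k$. By \eqref{temperate} and Young's inequality, $\|g_k\|_{X_{k,\nu}}\le C_Me^{C|\nu|}|k|^{-1/2}$. This gives the first claim, since $w_{k,\mu}\le\mu^2w_k$.

The equation reads $\hat h_k=-\hat p-\sigma_k\hat g_k$, which gives the last claim. As $w_k\ge|k|$, we have $\|g_k\|_{L^2}\le C_M|k|^{-1}$. So for fixed $\xi$ the function $k\mapsto\hat h_k(\xi)$ is bounded and holomorphic in $|\Im k|\ge\tau$. For $\xi\in\cG$, its Poisson integral at $\kappa(\xi)$ is therefore $\hat h_{\kappa(\xi)}(\xi)=-\hat p(\xi)$.
\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.} We first prove a contraction estimate, then apply it to the errors, and finally return to Sobolev norms.

\medskip
\underline{STEP 1}. We claim that, with $C_0=C_0(d,\alpha)\ge1$,
\begin{align}
\|\cB(p,h)\|_*&\le C_0A^{-1/2}\|p\|_\cH+C_0A\|h\|_\cY,\label{estB}\\
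\|\cS\cR(p,g,h)\|_\cX&\le C_0A^{-1/2}\|g\|_\cX+C_0A^2\big(\|p\|_\cH+\|h\|_\cY\big).\label{estR}
\end{align}
Proposition \ref{linear}(b) allows us to remove $\cS$. Applied to $G=\hat p$ and $G=\hat g_k$, it also bounds the contributions of $\cG^c$ by the first terms on the right.

On $\cG$ we use that $\cP(\kappa,\cdot)$ has integral one and that $\cP(\kappa,k)\le(\pi|k-\kappa|)^{-1}\le|\xi_d|/|\sigma_k|$. By Jensen's inequality and Proposition \ref{linear}(a),
\[
\frac1{|\xi_d|+\mu}\Big(\int_\Gamma\cP(\kappa,k)|\hat h_k|\,|dk|\Big)^2\le3A^2\int_\Gamma\frac{|\hat h_k|^2}{w_{k,\mu}}\,|dk| .
\]
This proves \eqref{estB}. For \eqref{estR} we use $w_{k,\mu}|\sigma_k|^{-2}\le9A^4/w_{k,\mu}$ on $\cG$, together with
\[
\int_\Gamma\frac{|k|^{-\delta}\,|dk|}{w_{k,\mu}(\xi)}\le\frac{C(\delta)}{|\xi_d|+\mu}.
\]
The last bound holds because $w_{k,\mu}\ge\mu|k|$ and $w_{k,\mu}\ge|\xi_d|(1+|k-\kappa|)$.

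Fix $A=16C_0^2$ and $\epsilon=(8C_0A^2)^{-1}$. Then
\[
\|\cB(p,h)\|_*+\epsilon\|\cS\cR(p,g,h)\|_\cX\le\tfrac38\big(\|p\|_\cH+\epsilon\|g\|_\cX\big)+C\|h\|_\cY .
\]
Let $\tau\ge\tau_0=C(1+M)^{2/\delta}$ with $C$ large. By Proposition \ref{nonlinear}(c), whenever $h=p\psi+\tilde qg$ with $\tilde q\in\cM$,
\begin{equation}\label{contraction}
\|\cB(p,h)\|_*+\epsilon\|\cS\cR(p,g,h)\|_\cX\le\tfrac12\big(\|p\|_\cH+\epsilon\|g\|_\cX\big).
\end{equation}

\medskip
\underline{STEP 2}. The set $\cM$ is convex and weakly compact in $\Wa$, and $\|p\|_\cH\le C_M\|p\|_{L^2}$ for $p$ supported in $\overline{B(0,R)}$. Hence $\{\hat p:p\in\cM\}$ is convex and closed for the Hilbert norm $\|\cdot\|_*$. So $\Pi$ is well defined, and $\|q-\Pi G\|_\cH\le\|\hat q-G\|_*$.

Put $e_n=\|q-q_n\|_\cH+\epsilon\|f-f^n\|_\cX$ and $r=F+qf$. By \eqref{eqf}, Proposition \ref{nonlinear}(a) and Lemma \ref{exact},
\[
e_0\le C_M,\qquad\cB(q,r)=\hat q,\qquad\cS\cR(q,f,r)=f .
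\]
Suppose that $e_n<\infty$, and set $p=q-q_n$, $g=f-f^n$ and $h=r-r^n=p\psi+q_ng$. By linearity,
\[
\cB(q_n,r^n)=\hat q-\cB(p,h),\qquad\cS\cR(q_n,f^n,r^n)=f-\cS\cR(p,g,h).
\]
So the next iterate is well defined, and \eqref{contraction} with $\tilde q=q_n$ gives $e_{n+1}\le e_n/2$. Thus $e_n\le C_M2^{-n}$.

\medskip
\underline{STEP 3}. For $p$ supported in $\overline{B(0,R)}$ we can write $p=(\chi e^{-\nu\cdot x})(e^{\nu\cdot x}p)$. Therefore
\[
\|p\|_{W^{-1/2,2}}^2\le C\int_{|\nu|\le1}\|e^{\nu\cdot x}p\|_{W^{-1/2,2}}^2\,d\nu\le C_M\|p\|_\cH^2,
\]
and the first estimate of the theorem follows. Next, \eqref{born} and Proposition \ref{nonlinear}(b), with $p=q$ and $\tilde q=0$, give \eqref{gain} with $\alpha'=\alpha+\delta/4$. Hence
\[
\|q_n^*-q\|_\Wa\le C_M\big(T_n^{\alpha+1/2}2^{-n}+T_n^{-\delta/4}\big)\le C_M2^{-cn},\qquad c=\frac\delta{4(2\alpha+1)}.\tag*{$\Box$}
\]

\medskip
\noindent\emph{Proof of Theorem \ref{stability}.} Estimate \eqref{gain} has just been proved. With $h$ as in \eqref{lin}, write
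\[
\mathcal D_{q,\tilde q}\,p(\xi)=\hat p(\xi)+\hat h_{\kappa(\xi)}(\xi).
\]
By \eqref{born}, $\widehat{q_{\theta_0}}-\widehat{\tilde q_{\theta_0}}=\mathcal D_{q,\tilde q}(q-\tilde q)$. So the upper bound in \eqref{bilip} follows from Proposition \ref{nonlinear}(b).

Suppose that the lower bound fails. Then there are $q_j,\tilde q_j\in\cM$ and $p_j$ supported in $\overline{B(0,R)}$ with
\[
\|p_j\|_\Wa=1,\qquad\|\jp\xi^\alpha\mathcal D_{q_j,\tilde q_j}p_j\|_{L^2(|\xi|>T)}\to0 .
\]
We may assume that the three sequences converge weakly in $\Wa$, to $q,\tilde q$ and $p$. Their Fourier transforms then converge locally uniformly. For $T'\ge T$, Proposition \ref{nonlinear}(b) gives
\[
\|\jp\xi^\alpha\hat p_j\|_{L^2(|\xi|>T')}\le o(1)+CM(T')^{-\delta/4},
\]
so $p\ne0$.

Fix $k$. We have $p_j\to p$ in $Y_k$. By Lemma \ref{fixedk} below and dominated convergence in the dyadic sum, the operators of multiplication by $q_j$, $\tilde q_j$ and $p_j$ converge in norm from $X_k$ to $Y_k$. So the solutions of \eqref{LSK} and \eqref{lin} converge in $X_k$, and the functions $h_k$, which are supported in a fixed ball, converge in $Y_k$. Hence $\mathcal D_{q_j,\tilde q_j}p_j\to\mathcal D_{q,\tilde q}\,p$ pointwise. The limit is continuous for $|\xi|>T$, $\xi_d\ne0$, so it vanishes there.

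Let $v,h$ solve \eqref{lin} for the limits, and let $k$ be real with $|k|>T$. The outgoing function $R_{|k|}(e^{ikx_d}(p+h_k))$ equals $e^{ikx_d}v_k$ in $B(0,R+1)$. Its far field is $(\hat p+\hat h_k)(|k|\theta-ke_d)$, which vanishes for $\theta$ in an open set, and so for all $\theta$ by analyticity. By Rellich's lemma \cite{CK}, $v_k=0$ in $R<|x|<R+1$. By holomorphy the same is true for all $k\in\Omega_\pm$.

Thus $g=\chi v$ satisfies $\Delta_kg_k=p+h_k$ with $h=p\psi+\tilde qg$. Lemma \ref{exact} and \eqref{contraction} give
\[
\|p\|_\cH+\epsilon\|g\|_\cX\le\tfrac12\big(\|p\|_\cH+\epsilon\|g\|_\cX\big)<\infty .
\]
Hence $p=0$, a contradiction.\hfill$\Box$

\subsection{Proofs of the key points}

The first lemma is a resolvent estimate of a standard type (compare \cite{Ho}). We include a proof because we need it uniformly for complex $k$.

\begin{lemma}\label{resolvent}
For $|k|\ge C$, the Fourier multiplier of $K_k$ is bounded in modulus by $C/w_k(\eta)$.
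\end{lemma}

\begin{proof}
By symmetry and continuity we may assume that $\Im k>0$. Let $k'=\Re k+it\Im k$ with $0<t<1$. Then $e^{-ik'x_d}\Phi_k$ is integrable, with Fourier transform $-1/s$, where
\[
s(\eta)=(\eta+k'e_d)\cdot(\eta+k'e_d)-k^2
\]
has no real zeros. Put $\tilde s=|s|+|\nabla s|+1$. We claim that
\begin{equation}\label{cube}
\Big|\int g/s\Big|\le C\|g\|_{C^1}/\tilde s(\eta_0)\qquad\text{if }\operatorname{supp}g\subset B(\eta_0,1).
\end{equation}
If $|s|\ge2(|\nabla s|+1)$ at $\eta_0$, then $|s|\ge|s(\eta_0)|/2$ on the ball, and \eqref{cube} is clear. Otherwise the identity $4k^2=\nabla s\cdot\nabla s-4s$ shows that, for some $j$, the number $m=|\partial_js(\eta_0)|$ is large and comparable to $\tilde s(\eta_0)$. In the variable $\eta_j$ we factor $s=(\eta_j-z_1)(\eta_j-z_2)$. Since $(z_1-z_2)^2=(\partial_js)^2-4s$, we have $|z_1-z_2|\ge m/2$ on each line that meets the ball. Now \eqref{cube} follows by partial fractions, because $|\int g\,(\eta_j-z)^{-1}d\eta_j|\le C\|g\|_{C^1}$ for all nonreal $z$.

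We have $\tilde s(\eta)\le C\jp{\eta-\eta_0}^2\tilde s(\eta_0)$, and $\hat\phi$ is a Schwartz function. So \eqref{cube} and a partition of unity give $|\hat\phi*s^{-1}|\le C/\tilde s$. Let $t\to1$. In the limit $s=\sigma_k$, and the identity above gives $w_k\le C\tilde s$.
\end{proof}

In what follows $\varrho\ge2$ and $b\in\R$, and
\[
I=\{k:\Im k=b,\ \varrho\le|k|<2\varrho\},\qquad\lambda(t)=1+\frac{t^2}{\varrho+t}.
\]
The function $\lambda$ is increasing for $t\ge0$, and $\lambda(2t)\le4\lambda(t)$.

\begin{lemma}\label{integrals}
Let $N\ge1$, $\mu\ge1$ and $\beta\in\C^d$.
\begin{enumerate}
\item[(i)] For every ball $B\subset\R^d$ of radius $N$, and all $\nu\in\R^d$ and $k\in\C$,
\[
\int_B\frac{d\eta}{w_k(\eta+i\nu)\,w_k(\eta+i\nu+\beta)}\le C\,\frac{N^{d_*-3}\log^2(2N)}{|\beta|}.
\]
\item[(ii)] Let $J_k(\beta)=\int_{|\eta|\le N}\big(w_k(\eta)\,w_{k,\mu}(\eta+\beta)\big)^{-1}d\eta$ and $m=|\beta_d|+\mu$. Then
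\[
\sup_{k\in I}J_k(\beta)\le C\,\frac{N^{d_*-3}\log^2(\varrho N)}m,\qquad
\int_IJ_k(\beta)\,|dk|\le C\,\frac{N^{d_*-1}\log^2(\varrho N)}{\varrho\,m}.
\]
If $\beta$ is real and $|\beta|\ge8N$, both bounds also hold with $m=\lambda(|\beta|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each case call the two weights $W_1$ and $W_2$. We will use
\begin{equation}\label{split}
\frac1{W_1W_2}=\frac1{W_1+W_2}\Big(\frac1{W_1}+\frac1{W_2}\Big),\qquad W_1+W_2\ge|\ell|+|\beta|,
\end{equation}
where $\ell=\sigma_k(\xi+\beta)-\sigma_k(\xi)=2\beta\cdot\xi+\beta\cdot\beta+2k\beta_d$.

(i) First, for every affine hyperplane $H\subset\R^d$,
\begin{equation}\label{plane}
\int_{H\cap B}\frac{dS(\eta)}{w_k(\eta+i\nu)}\le CN^{d_*-3}\log(2N).
\end{equation}
Indeed, in orthonormal coordinates $y$ on $H$ we have $w_k\ge1+|\Re\sigma_k|=1+||y-y_0|^2-r|$ for some $y_0$ and some $r\in\R$. In two variables the set $\{||y-y_0|^2-r|\le t\}$ has area at most $2\pi t$, so the integral over a disc of radius $N$ is at most $C\log(2N)$. For $d\ge3$, the other $d-3$ variables contribute $CN^{d-3}$. For $d=2$ the same set has length at most $C\sqrt t$, and the integral is bounded.

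One of $\Re\beta$, $\Im\beta$ has length at least $|\beta|/2$. If $t$ is the coordinate of $\eta$ in that direction, then $W_1+W_2\ge|\beta|(1+|t-t_0|)$ for some $t_0$. Use \eqref{split}, apply \eqref{plane} for fixed $t$, and integrate in $t$.

(ii) The first bound follows from (i) if $|\beta_d|\ge\mu$. It also follows from (i) with $m=\lambda(|\beta|)$, since $\lambda(t)\le1+t$. If $|\beta_d|\le\mu$, then
\begin{equation}\label{smallbeta}
W_2\ge\mu(|k|+|\eta_d|),
\end{equation}
and we apply \eqref{plane} to $W_1$ for fixed $\eta_d$.

For the second bound write $k=a+ib$, fix $\eta'$, and change variables from $(a,\eta_d)$ to $(a,t)$, where $t=a+\eta_d$ and $|t|\le N+2\varrho$. Since $\sigma_k(\xi)=\xi'\cdot\xi'+(\xi_d+k)^2-k^2$, each of the two symbols has the form $z^2-k^2$, with $z\in\C$ depending on $t$ but not on $a$. On $I$ we have $|z^2-k^2|\ge\varrho\min_\pm|k\pm z|$ and $W_j\ge\varrho$. So for fixed $t$,
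\[
\int_I\Big(\frac1{W_1}+\frac1{W_2}\Big)da\le\frac{C\log\varrho}\varrho .
\]
The integration in $\eta'$ contributes $CN^{d-1}$. By \eqref{split}, it remains to bound $W_1+W_2$ from below by a function $W(t)$ with $\int dt/W(t)\le C\log(\varrho N)/m$.

Now $\ell$ equals $2\beta_dt$ plus a constant. If $|\beta_d|\ge\mu$ we take $W=|\ell|+|\beta_d|$. If $|\beta_d|\le\mu$ we take $W=\mu(1+|t|)/2$, by \eqref{smallbeta}. This settles $m=|\beta_d|+\mu$.

Finally, let $\beta$ be real with $|\beta|\ge8N$. If $|\beta_d|+\mu\ge|\beta|^2/(16\varrho)$, then $\lambda(|\beta|)\le C(|\beta_d|+\mu)$ and we are done. Otherwise
\[
|\ell|\ge|\beta|^2-2N|\beta|-4\varrho|\beta_d|\ge|\beta|^2/2 .
\]
We take $W=\varrho+|\beta|+|\beta|^2/2$, which is at most $2(W_1+W_2)$, and obtain $\int dt/W\le C/\lambda(|\beta|)$.
\end{proof}

For a fixed wave number, products can be estimated in a range larger than \eqref{range}.

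\begin{lemma}\label{fixedk}
Let $\alpha\ge0$, $\alpha>d_*/2-2$ and $k\in I$, and put $c_N=N^{d_*/2-2-\alpha}\log(2N)\min(1,N^2/\varrho)$. For dyadic $L$ and all $\nu$,
\begin{equation}\label{dyadic}
\|(P_Lq)g\|_{Y_{k,\nu}}\le CL^\alpha c_L\|P_Lq\|_{L^2}\|g\|_{X_{k,\nu}} .
\end{equation}
If $\hat g(\cdot+i\nu)$ is supported in a ball of radius $2N$ with $1\le N\le L$, then $L^\alpha c_L$ can be replaced by $N^\alpha c_N$. Moreover, with $\delta_1=\frac13\min(1,\alpha-d_*/2+2)\ge\delta$,
\begin{equation}\label{product}
\sum_Lc_L\le C\varrho^{-\delta_1},\qquad\|qg\|_{Y_{k,\nu}}\le C\varrho^{-\delta_1}\|q\|_\Wa\|g\|_{X_{k,\nu}} .
\end{equation}
\end{lemma}

\begin{proof}
Let $\hat g(\cdot+i\nu)$ be supported in a ball $B$ of radius $2N$, with $N\le L$. The Cauchy--Schwarz inequality in the convolution and Fubini's theorem give
\begin{equation}\label{CS}
\|(P_Lq)g\|_{Y_{k,\nu}}^2\le\|g\|_{X_{k,\nu}}^2\int_{\R^d}|\widehat{P_Lq}(\beta)|^2\int_B\frac{d\eta}{w_k(\eta+i\nu)\,w_k(\eta+i\nu+\beta)}\,d\beta .
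\end{equation}
The inner integral is at most $CN^{d_*}/\varrho^2$, because $w_k\ge\varrho$. This suffices if $L=1$. If $L\ge2$, then $|\beta|\ge L/2$, and by Lemma \ref{integrals}(i) the integral is also at most $CN^{d_*-4}\log^2(2N)$. So it is at most $C(N^\alpha c_N)^2$.

For general $g$, split $\hat g(\cdot+i\nu)$ along a grid of cubes of diameter $L$. The products of the pieces with $P_Lq$ have boundedly overlapping frequency supports, so \eqref{dyadic} follows from the case $N=L$. Finally, summing separately over $L^2\le\varrho$ and $L^2>\varrho$ gives $\sum c_L\le C\varrho^{-3\delta_1/2}\log\varrho$, and \eqref{product} follows.
\end{proof}

To estimate $p\psi$ in terms of the weak norm $\|p\|_\cH$ we must use that $p$ does not depend on $k$. For a family $g=(g_k)_{k\in I}$ put
\[
[g]^2=\sup_NN^{2\alpha}\Big(\varrho\sup_{k\in I}\|P_Ng_k\|_{X_k}^2+\lambda(N)\int_I\|P_Ng_k\|_{X_k}^2|dk|\Big),
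\]
and define $[h]_*$ in the same way with $Y_k$ in place of $X_k$. By Lemma \ref{resolvent}, $[Kh]\le C[h]_*$ for large $\varrho$. The next lemma is the only place where the exponent $11/6$ is needed.

\begin{lemma}\label{allk}
Assume \eqref{range}, and let $p\in\Wa$ be compactly supported and independent of $k$. Then
\begin{equation}\label{algebra}
[p]_*\le C(\log\varrho)^{1/2}\|p\|_\Wa,\qquad[pg]_*\le C\varrho^{-\delta}\|p\|_\Wa[g].
\end{equation}
Moreover, for all $\mu\ge1$ and $\nu\in\R^d$, with $\xi=\eta+i\nu$,
\begin{equation}\label{weak}
\int_I\int_{\R^d}\frac{|\widehat{pg_k}(\xi)|^2}{w_{k,\mu}(\xi)}\,d\eta\,|dk|\le C\varrho^{-2\delta}[g]^2\int_{\R^d}\frac{|\hat p(\xi)|^2}{|\xi_d|+\mu}\,d\eta .
\end{equation}
\end{lemma}

\begin{proof}
We start with \eqref{weak}. Replace $g_k$ by $P_Ng_k$. As in \eqref{CS}, the left side is at most
\[
\int_{\R^d}|\hat p(\xi)|^2\int_I\|P_Ng_k\|_{X_k}^2\,J_k(\xi)\,|dk|\,d\eta,
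\]
where $J_k$ is as in Lemma \ref{integrals}, with radius $2N$. In the integral over $I$ we may take out the supremum of either factor. By the two bounds in Lemma \ref{integrals}(ii),
\begin{equation}\label{piece}
\int_I\int_{\R^d}\frac{|\widehat{pP_Ng_k}(\xi)|^2}{w_{k,\mu}(\xi)}\,d\eta\,|dk|\le Cb_N^2[g]^2\int_{\R^d}\frac{|\hat p(\xi)|^2}{m(\xi)}\,d\eta,
\end{equation}
where $m(\xi)=|\xi_d|+\mu$ and
\[
b_N^2=N^{d_*-3-2\alpha}\log^2(\varrho N)\,\min\Big(\frac1{\lambda(N)},\frac{N^2}{\varrho^2}\Big).
\]
If $\nu=0$, the same argument applies to any $p\in L^2$ with $\hat p$ supported in $|\eta|\ge16N$, and gives \eqref{piece} with $m=\lambda(|\eta|)$.

Put $t=N\varrho^{-3/4}$. Then $N^{2/3}\cdot N^2/\varrho^2=t^{8/3}$, and $N^{2/3}/\lambda(N)\le t^{-4/3}+t^{-1/3}$. Since $d_*-3-2\alpha\le2/3-6\delta$ and $6\delta\le2$, we get
\begin{equation}\label{sumb}
b_N^2\le C\varrho^{-9\delta/2}\log^2(\varrho N)\min(t^{2/3},t^{-1/3}),\qquad\text{so}\qquad\sum_Nb_N\le C\varrho^{-\delta}.
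\end{equation}
Now \eqref{weak} follows from \eqref{piece} and the triangle inequality.

For the second estimate in \eqref{algebra}, fix a dyadic $N'$ and write
\[
P_{N'}(pg)=\sum_{L,N}P_{N'}(P_Lp\,P_Ng).
\]
Consider first the terms with $N>N'/64$. They vanish unless $N$ is comparable to $\max(L,N')$, so there are boundedly many of them for each $L$. The weights $N'^{2\alpha}$ and $\lambda(N')$ are at most a constant times the weights at $N$. By \eqref{dyadic}, these terms contribute at most $C\sum_Lc_L\|p\|_\Wa[g]$ to $[pg]_*$.

In the terms with $N\le N'/64$ we have $N'/2\le L\le2N'$. For the supremum over $I$, the localized form of \eqref{dyadic} gives the contribution $C\sum_Nc_N\|p\|_\Wa[g]$. For the integral over $I$ we apply \eqref{piece} to $P_Lp$, with $\mu=1$ and $m=\lambda(|\eta|)\ge c\lambda(N')$. This gives the contribution $C\sum_Nb_N\|p\|_\Wa[g]$. We conclude by \eqref{product} and \eqref{sumb}.

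For the first estimate in \eqref{algebra}, the supremum over $I$ is controlled by $w_k\ge\varrho$. It remains to check that
\[
\int_I\frac{|dk|}{w_k(\eta)}\le C\log\varrho\,\min\Big(1,\frac\varrho{|\eta|^2}\Big).
\]
The bound by a constant is clear. If $|\eta_d|\le|\eta|^2/(8\varrho)$, then $w_k\ge|\eta|^2/2$. Otherwise we use $w_k\ge|\eta_d|(1+|k-\kappa(\eta)|)$.
\end{proof}

\noindent\emph{Proof of Proposition \ref{nonlinear}.} By Lemma \ref{resolvent}, \eqref{product} and \eqref{algebra}, for any potential $\tilde q\in\cM$ the operator $g\mapsto K_k(\tilde qg)$ has norm at most $CM\varrho^{-\delta}$, both in $X_k$ and for $[\,\cdot\,]$. We choose $k_0$ so that this is at most $1/2$ when $\varrho\ge k_0$. Then \eqref{LSK} and \eqref{lin} are solved by Neumann series. The multiplier of $K_k$ is continuous in $k\in\Omega_\pm$, holomorphic in the interior, and $O(\jp\eta^{-2})$ locally uniformly in $k$. So the terms of the series, and their sums, are continuous and holomorphic. As $\|p\|_{Y_k}\le|k|^{-1/2}\|p\|_\Wa$, this proves (a). It also gives
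\begin{equation}\label{bounds}
[\psi]\le CM(\log\varrho)^{1/2},\qquad[v]\le C(\log\varrho)^{1/2}\|p\|_\Wa,\qquad[h]_*\le CM\varrho^{-\delta}(\log\varrho)^{1/2}\|p\|_\Wa .
\end{equation}

For the first estimate in (c), apply \eqref{weak} to $g=\psi$, with $b=\pm\tau$ and $\varrho=2^j\tau$. Then integrate in $\nu$ against the Gaussian and sum over $j\ge0$. The second estimate follows from \eqref{product}, since $w_k\le w_{k,\mu}$ and $|k|^{-2\delta}\le\tau^{-\delta}|k|^{-\delta}$ on $\Gamma$.

For (b) take $b=0$. The level sets of $\kappa$ in $\R^d$ are the Ewald spheres $S_k=\{\xi:|\xi+ke_d|=|k|\}$, with the origin removed, and $d\xi=\frac{|\xi|^2}{2k^2}\,dS\,dk$. For $k\in I$ and $\xi\in S_k$ we have $|\xi|\le4\varrho$ and $w_k(\xi)\le C\varrho$. Hence
\[
\frac{|\xi|^2}{k^2}\jp\xi^{2\alpha+\delta/2}\le C\varrho^{3\delta/2}\omega_k(\xi),\qquad\omega_k(\xi):=\frac{\jp\xi^{2\alpha-\delta}\lambda(\jp\xi)}{w_k(\xi)}.
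\]
Since $h_k=\chi h_k$, we have $|\hat h_k|^2\le C|\hat\chi|*|\hat h_k|^2$. Also $\omega_k(\xi)\le C\jp{\xi-\eta}^C\omega_k(\eta)$, and the part of $S_k$ in any unit ball has bounded area. Therefore
\[
\int_I\int_{S_k}\omega_k|\hat h_k|^2dS\,dk\le C\int_I\int_{\R^d}\omega_k|\hat h_k|^2d\eta\,dk\le C\sum_NN^{-\delta}[h]_*^2 .
\]
By \eqref{bounds}, the region $\kappa(\xi)\in I$ contributes at most $CM^2\varrho^{-\delta/2}\log\varrho\,\|p\|_\Wa^2$ to the square of the norm in (b). It remains to sum over $\varrho=2^jk_0$.\hfill$\Box$

\medskip
\noindent\emph{Proof of Proposition \ref{linear}.} (a) For $\xi\in\cG$ and $k\in\Gamma$ we have $|k-\kappa|\ge|\Im\kappa|/2$. Hence $|\sigma_k|\ge2\tau(|\xi|+|\kappa|)$. Also $|\sigma_k|\ge2\tau|k-\kappa|$. Averaging the two gives $|\sigma_k|\ge\tau(|\xi|+|k|)\ge\tau^2$, and (a) follows.

(b) We first show that $\cG^c$ is thin. For every ball $B\subset\C^d=\R^{2d}$ of radius $\mu$,
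\begin{equation}\label{thin}
|\cG^c\cap B|\le C\tau\mu^{2d-1}=CA^{-1}\mu^{2d}.
\end{equation}
The set $\{|\xi_d|<\tau\}$ clearly obeys this bound. Consider the real cubic polynomial
\[
\Theta(\xi)=\Im\big((\xi\cdot\xi)\bar\xi_d\big)=-2|\xi_d|^2\Im\kappa(\xi).
\]
On the rest of $\cG^c$ we have $|\Theta|<\tau(4|\xi||\xi_d|+2|\xi\cdot\xi|)$. The real gradient of $\Theta$ has the same length as
\[
Z=2i\partial_\xi\Theta=\big(2\bar\xi_d\xi',\ 2|\xi_d|^2-\overline{\xi\cdot\xi}\big).
\]
We have $|\xi_d||\xi'|\le|Z|/2$ and $|\xi_d|^2\le|Z|+|\xi'|^2$. Treating separately the cases $|\xi'|\le|\xi_d|$ and $|\xi'|\ge|\xi_d|$, we get $|\xi_d|^2\le3|Z|/2$. So $|\xi||\xi_d|\le2|Z|$ and $|\xi\cdot\xi|\le4|Z|$.

It follows that the rest of $\cG^c$ is covered by the $2d$ sets $\{|\Theta|<C\tau|\partial_j\Theta|\}$, one for each real coordinate. On a line in the $j$th direction, $|\partial_j\Theta/\Theta|$ is at most the sum of the inverse distances to the complex roots of $\Theta$, of which there are at most three. (If $\Theta$ is constant on the line, the set does not meet it.) So the $j$th set meets each such line in length at most $C\tau$. This proves \eqref{thin}.

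The isometry follows from Plancherel's theorem for fixed $\nu$ and the identity
\[
\int_{\R^d}e^{2\nu\cdot x-|\nu|^2/\mu^2}d\nu=(\pi\mu^2)^{d/2}e^{\mu^2|x|^2},
\]
and the formula defining $\cS$ is that of its adjoint. Computing the Gaussian integral in $x$ gives
\[
\widehat{\cS G}(\xi)=\Big(\frac\pi{\mu^2}\Big)^{d/2}\int_{\C^d}e^{-(\xi-\bar\zeta)\cdot(\xi-\bar\zeta)/4\mu^2}\,G(\zeta)\,d\gamma(\zeta).
\]
Write $G^\sharp(\xi)=\omega(\xi)^{1/2}e^{-|\Im\xi|^2/2\mu^2}|G(\xi)|$. Both choices of $\omega$ satisfy \eqref{temperate}. Taking absolute values, we obtain
\[
(\widehat{\cS G})^\sharp\le E*G^\sharp\quad\text{on }\R^{2d},\qquad E(\xi)=\mu^{-2d}(1+|\xi|/\mu)\,e^{-|\xi|^2/4\mu^2}.
\]
Now $\int E\le C$, and \eqref{thin} gives $\sup_\zeta\int_{\cG^c}E(\xi-\zeta)\,d\xi\le C/A$. Schur's test completes the proof. All constants here depend only on $d$.\hfill$\Box$

\section{Sharpness of the range}

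The sum in \eqref{sumb} is concentrated near $N=\varrho^{3/4}$, and we now build an example at that scale. One part of the potential deflects the incident wave by angles of size $\varrho^{-1/4}$ and focuses it. Another part, placed at the focus, reflects it backwards. As in \cite{Me}, we rule out cancellations by making $\hat q$ nonnegative.

\medskip
\noindent\emph{Proof of Theorem \ref{sharp}.} We first treat the quadratic term of the Born series, and then the whole series.

\medskip
\underline{STEP 1}. Let $q\in\Wa$ be supported in $B(0,R)$, with norm at most $1$. Lemmas \ref{resolvent} and \ref{fixedk} apply because $\alpha>d/2-2$. So for $0\le t\le1$ and real $\xi$ with $k=\kappa(\xi)$ large and positive,
\begin{equation}\label{series}
\widehat{(tq)_{\theta_0}}(\xi)-t\hat q(\xi)=\sum_{m\ge1}t^{m+1}Q_m(\xi),\qquad|Q_m(\xi)|\le(Ck^{-\delta_1})^m,
\end{equation}
where $Q_m(\xi)$ is the Fourier transform of $(qK_k)^mq$ at $\xi$. In particular,
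\[
Q_1(\xi)=\frac1{(2\pi)^d}\int_{\R^d}\frac{\hat q(\xi-\eta)\hat q(\eta)}{-\sigma_k(\eta)+i0}\,d\eta .
\]
If $\hat q$ is real, it follows that
\begin{equation}\label{imag}
-\Im Q_1(\xi)=\frac\pi{2k(2\pi)^d}\int_{S_k}\hat q(\xi-\eta)\hat q(\eta)\,dS(\eta).
\end{equation}

For large $j$ put $\varrho=2^j$ and $N=\varrho^{3/4}$. Consider the caps and the box
\begin{gather*}
\Sigma_k=\big\{\big(\eta',\sqrt{k^2-|\eta'|^2}-k\big):|\eta'|\le N\big\}\subset S_k,\\
V_j=\{\xi:|\xi'|\le N,\ |\xi_d+2\varrho|\le\varrho^{1/2}\}.
\end{gather*}
Let $U_j$ be the $2$-neighbourhood of $\Sigma_\varrho$, so that $|U_j|$ is comparable to $N^{d-1}$. Let $V_j^*$ be $V_j$ dilated by $3$ about its centre.

If $\xi\in V_j$, then $k=\kappa(\xi)$ satisfies $|k-\varrho|\le\varrho^{1/2}$. For such $k$, the last coordinate on $\Sigma_k$ is at most $\varrho^{1/2}$ in modulus, and its derivative in $k$ is at most $N^2/\varrho^2=\varrho^{-1/2}$. Hence
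\begin{equation}\label{inclusion}
B(\eta,1)\subset U_j,\qquad B(\xi-\eta,1)\subset V_j^*\qquad\text{for }\xi\in V_j,\ \eta\in\Sigma_{\kappa(\xi)} .
\end{equation}
Take a real even $\varphi\in C_c^\infty(B(0,R))$ with $\hat\varphi\ge0$ and $\hat\varphi(0)>0$. Define $q$ by
\[
\hat q=\sum_{j\ge j_0}j^{-2}\,\hat\varphi*\Big(\frac{1_{U_j\cup(-U_j)}}{N^\alpha|U_j|^{1/2}}+\frac{1_{V_j^*\cup(-V_j^*)}}{\varrho^\alpha|V_j|^{1/2}}\Big).
\]
Then $q$ is real and supported in $B(0,R)$, and $\hat q\ge0$. The $j$th term has $\Wa$ norm at most $Cj^{-2}$, so $\|q\|_\Wa\le1$ if $j_0$ is large. In \eqref{imag} we keep only the cap and the $j$th term. By \eqref{inclusion}, on $V_j$ we have
\begin{equation}\label{lower}
-\Im Q_1\ge c\,j^{-4}\varrho^{-1-\alpha}N^{\frac{d-1}2-\alpha}|V_j|^{-1/2}=c\,j^{-4}\varrho^{-\alpha_0}|V_j|^{-1/2}.
\end{equation}

\medskip
\underline{STEP 2}. Fix $\alpha'>\alpha_0$ and let
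\[
\Lambda_j(t)=\varrho^{\alpha'}|V_j|^{-1/2}\,\Im\int_{V_j}\big(\widehat{(tq)_{\theta_0}}-t\hat q\big)\,d\xi .
\]
By \eqref{series}, there is $m_0$ independent of $j$ such that $\Lambda_j$ differs by at most $1$ on $[0,1]$ from its Taylor polynomial of degree $m_0$, for all large $j$. By \eqref{lower}, the coefficient of $t^2$ has modulus at least $y_j=cj^{-4}2^{j(\alpha'-\alpha_0)}$.

By Remez's inequality, if a real polynomial $P$ of degree at most $m_0$ has a coefficient of modulus at least $y$, then
\[
|\{t\in[0,1]:|P(t)|\le y^{1/2}\}|\le C(m_0)\,y^{-1/(2m_0)}.
\]
For $y=y_j$ these measures are summable in $j$. By the Borel--Cantelli lemma, $|\Lambda_j(t)|\to\infty$ for almost every $t\in[0,1]$.

On the other hand, for large $j$ the Cauchy--Schwarz inequality bounds $|\Lambda_j(t)|$ by a constant times the left side of \eqref{gain} for the potential $tq$. So that quantity is infinite for almost every $t$. We let $\alpha'$ decrease to $\alpha_0$ along a sequence, and choose $t$ as small as we wish outside the resulting null set.\hfill$\Box$

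\end{document}
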